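\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\lesa}{\lesssim}
\newcommand{\jT}{\langle T\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfd}{\mathsf d}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[The sharp threshold for GWP for the DKG equation]{The Sharp Regularity Threshold for Global Well-Posedness of the Dirac-Klein-Gordon Equation on $\RR^{1+1}$}
\author{Claude}
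\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\sigma_*=(\sqrt{17}-1)/8$. We prove that the Dirac-Klein-Gordon equation on $\RR^{1+1}$ with a massless scalar field is globally well-posed for spinor data in $H^s$ if and only if $s\ge-\sigma_*$. For every $-\frac12<s<-\sigma_*$ the equation is locally well-posed and its smooth solutions are global, but some solutions with compactly supported $H^s$ data blow up in finite time. The global existence statement holds for all values of the masses.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the global behaviour of rough solutions to the Dirac-Klein-Gordon (DKG) equation
\begin{equation}\label{DKG}
\p_t\psi_\pm\pm\p_x\psi_\pm=i(\phi-M)\psi_\mp,\qquad (\p_t^2-\p_x^2+m^2)\phi=2\Re(\psi_+\overline{\psi_-})
\end{equation}
on $\RR^{1+1}$. Here $\psi_\pm$ are complex valued, $\phi$ is real valued, $m,M\in\RR$, and
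$$(\psi,\phi,\p_t\phi)(0)=(\psi_0,\phi_0,\phi_1)\in\mathcal H^{s,r}:=H^s\times H^r\times H^{r-1}.$$

The local theory is complete. Machihara, Nakanishi, and Tsugawa \cite{MNT} proved local well-posedness in the region
\begin{equation}\label{LWP}
s>-\tfrac12,\qquad |s|\le r\le s+1.
\end{equation}
The time of existence is bounded below on bounded sets of data, and the solution depends continuously on the data. The equation is ill-posed for all other exponents, see \cite{MO} and the references there.

The global theory rests on conservation of the charge $\|\psi(t)\|_{L^2}^2$. Smooth solutions are global by Chadam \cite{Chadam}, and so are all solutions with $s\ge0$ in (\ref{LWP}), see \cite{Bournaveas,MNT}. When $s<0$ the charge may be infinite. Selberg \cite{Selberg} reached $s>-\frac18$ with the truncation method of Bourgain \cite{Bourgain}, and Tesfahun \cite{Tesfahun} enlarged the range of $r$ with the $I$-method. The best result in the literature, to our knowledge, is that of Candy \cite{Candy}, which gives global well-posedness (GWP) for
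$$-\tfrac16<s<0,\qquad s-\tfrac14+\sqrt{(s-\tfrac14)^2-s}<r\le s+1.$$
These papers ask how little regularity suffices for global existence. One might expect the answer to be (\ref{LWP}). This is false, and the true threshold is the positive root of $4\sigma^2=1-\sigma$,
$$\sigma_*=\frac{\sqrt{17}-1}{8}=0.390\ldots$$

\begin{theorem}\label{main}
Let $-\frac12<s<0$, $-s\le r\le s+1$, and $M\in\RR$.
\begin{enumerate}
\item[(i)] If $s\ge-\sigma_*$, then (\ref{DKG}) is globally well-posed in $\mathcal H^{s,r}$ for every $m\in\RR$.
\item[(ii)] If $s<-\sigma_*$ and $m=0$, then there are compactly supported data $\psi_0\in H^s$, $(\phi_0,\phi_1)\in H^1\times L^2$ whose solution blows up in $\mathcal H^{s,r}$ in finite time.
\end{enumerate}
\end{theorem}

\begin{remark}
For $m=0$, Theorem \ref{main} and the results quoted above decide GWP for every pair $(s,r)$. We do not prove (ii) for $m\neq0$. The construction needs $\phi$ to be very small on certain rectangles, and the term $m^2\phi$ disturbs this.
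\end{remark}

The main part of the theorem is (ii). The following heuristic explains the threshold. Put $\sigma=-s$, so that a wave packet of frequency $\nu$ may carry charge $\nu^{2\sigma}$.
\begin{itemize}
\item If this packet crosses a region where $\phi\approx\Phi$, it leaves a step in $\phi$ of height $J=\Phi\nu^{2\sigma-1}$ and width $\Phi^2/\nu^2$. The width is $J^{-2}$ when $J=\Phi^{\sigma/(1-\sigma)}$.
\item If the step then reaches a region where the background field is small, it acts as a moving mirror. It lowers the frequency of a second packet, of frequency $J^2$ and charge $J^{4\sigma}$, without changing its charge.
\item Charge at low frequency generates a field of its own size. The new field has size $J^{4\sigma}=\Phi^{4\sigma^2/(1-\sigma)}$.
\end{itemize}
This cycle amplifies exactly when $\sigma>\sigma_*$. To repeat it, the new field must again be large and then small along one light ray. We arrange this with many weak mirrors, for which the third step reduces to a linear equation solved by Bessel functions. The main analytic difficulty is the stability of the resulting high frequency solution, whose effective mass $\phi-M$ is very large and changes sign.

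Several ideas come from elsewhere. Frequency envelopes are due to Tao \cite{Tao}. Blow-up through a cascade of layers, each amplified by its predecessors, has been developed for fluid equations, see \cite{CMZ,ABC}, and correcting an approximate solution backwards in time goes back at least to Merle \cite{Merle}. We absorb the nonlinearity into the phase in the spirit of Grenier \cite{Grenier}, use multiphase expansions as in \cite{JMR}, and regularise a vanishing coefficient as in \cite{CJS}. A threshold between GWP and rough blow-up was recently found by Wang \cite{Wang} for the periodic Zakharov system. There it lies at the end of the known local theory, whereas $-\sigma_*$ is interior to (\ref{LWP}).

Section \ref{sec-lin} contains the linear estimates, and Section \ref{sec-gwp} the proof of (i). In Section \ref{sec-blow} we reduce (ii) to a proposition describing one cycle. This is proved in Sections \ref{sec-packet}--\ref{sec-stab}, which construct wave packets, assemble them, and establish stability.

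\medskip
\textbf{Notation}: We use the null coordinates $a=\frac{t-x}2$, $b=\frac{t+x}2$, and from now on write $\psi=(u,v)=\sqrt2(\psi_+,\psi_-)$. Then (\ref{DKG}) becomes
\begin{equation}\label{null}
\p_bu=i(\phi-M)v,\qquad \p_av=i(\phi-M)u,\qquad \p_a\p_b\phi+m^2\phi=\Re(u\bar v).
\end{equation}
In mixed norms the inner norm is written on the right. For dyadic $\lambda\ge1$, $P_\lambda$ and $P_{\le\lambda}$ are smooth Littlewood-Paley projections, with $P_1=P_{\le1}$. They act in $x$, except in Section \ref{sec-stab} where they act in $a$.

\section{Linear Estimates}\label{sec-lin}

In this section and the next we work on $[0,T_0]\times\RR$, and constants may depend on $T_0$, $m$, $M$. Define
\begin{align*}
\|\psi\|_\cX&=\|\psi\|_{L^\infty_tL^2_x}+\|u\|_{L^\infty_bL^2_a}+\|v\|_{L^\infty_aL^2_b},\qquad
\cY=L^2_aL^\infty_b+L^2_bL^\infty_a+L^2_tL^\infty_x,\\
\|(F,G)\|_\cZ&=\|F\|_{L^2+L^1_bL^2_a}+\|G\|_{L^2+L^1_aL^2_b}.
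\end{align*}

\begin{lemma}\label{energy}
If $\phi$ is real, $\p_bu=i(\phi-M)v+F$, and $\p_av=i(\phi-M)u+G$, then
$$\|\psi\|_\cX\lesa\|\psi(0)\|_{L^2}+\|(F,G)\|_\cZ$$
with a constant independent of $\phi$. Moreover
$$\|(fv,fu)\|_\cZ\lesa\|f\|_\cY\|\psi\|_\cX,\qquad \|P_{\le\lambda}(F,G)\|_{L^2}\lesa\lambda^{\frac12}\|(F,G)\|_\cZ.$$
\begin{proof}
For the first bound, integrate $\p_b|u|^2+\p_a|v|^2=2\Re(F\bar u+G\bar v)$ over regions bounded by null lines and time slices. The second is H\"older's inequality. The third is Young's inequality in the variable carrying the $L^1$ norm.
\end{proof}
\end{lemma}

The next lemma bounds the charge which can pass from high to low frequencies. Let $\mathcal S_\phi$ be the solution operator of the linear Dirac equation in (\ref{null}).

\begin{lemma}\label{leak}
If $\mu\ge8\lambda$, then
$$\|P_{\le\lambda}\mathcal S_\phi P_\mu\|_{L^2\to\cX}\lesa\omega_\mu:=\sum_\xi\min\Big(1,\frac\xi\mu\Big)\|P_\xi\phi\|_\cY.$$
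\begin{proof}
Let $\tau_y$ be translation in $x$. Since $\tau_y\mathcal S_\phi=\mathcal S_{\tau_y\phi}\tau_y$, Lemma \ref{energy} gives
$$\|[\mathcal S_\phi,\tau_y]\|_{L^2\to\cX}\lesa\|\tau_y\phi-\phi\|_\cY\lesa\sum_\xi\min(1,|y|\xi)\|P_\xi\phi\|_\cY.$$
Choose a multiplier $\widetilde P_\mu$ at frequency $\mu$ with $\widetilde P_\mu P_\mu=P_\mu$ and $P_{\le\lambda}\widetilde P_\mu=0$. The operator to be estimated is $P_{\le\lambda}[\mathcal S_\phi,\widetilde P_\mu]P_\mu$, so it suffices to integrate against the kernel of $\widetilde P_\mu$.
\end{proof}
\end{lemma}

\section{Global Well-Posedness}\label{sec-gwp}

Let $\sigma=-s\in(0,\sigma_*]$ and $\sigma\le r\le1-\sigma$. Fix $0<\delta\ll\min(\sigma,\frac12-\sigma)$. Choose $(c_\lambda)\in\ell^2$ with $c_1\ge1$, $c_\lambda\le\max(\frac\lambda\mu,\frac\mu\lambda)^\delta c_\mu$, and
$$\lambda^{-\sigma}\|P_\lambda\psi_0\|_{L^2}+\lambda^r\|P_\lambda\phi_0\|_{L^2}+\lambda^{r-1}\|P_\lambda\phi_1\|_{L^2}\le c_\lambda.$$
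The same envelope serves for all frequency truncations of the data. By the local theory, it is therefore enough to bound smooth solutions in $L^\infty_t\mathcal H^{s,r}$ in terms of $(c_\lambda)$ and $T_0$.

Put $x_\lambda=c_\lambda\lambda^\sigma$. Let $N$ be a large dyadic number, and write $\psi_N=P_{\le N}\psi$ and $\psi_\lambda=P_\lambda\psi$ for $\lambda>N$. Let $\cY'=\cY\cap L^\infty_tL^2_x$, and let $I_b$ denote integration along $a=\mathrm{const}$ from $t=0$.

\begin{lemma}\label{bil1}
Suppose that $\|\psi_\lambda\|_\cX\lesa x_\lambda\le D_\lambda$ and $\|\p_bu_\lambda\|_{L^2}+\|\p_av_\lambda\|_{L^2}\lesa D_\lambda$. Then $\|P_\xi I_b(u_\lambda\bar v_\mu)\|_{\cY'}\lesa x_\lambda x_\mu$, and if $\mu>N$,
$$\|P_\xi I_b(u_\lambda\bar v_\mu)\|_{\cY'}\lesa\min(\xi,\mu)^{\frac12}\mu^{-1}(D_\lambda x_\mu+x_\lambda D_\mu).$$
\begin{proof}
The first bound holds in $L^2_aL^\infty_b\subset\cY'$ by Cauchy-Schwarz. For the second let $V=(2\p_x)^{-1}v_\mu$. Since $2\p_x=\p_b-\p_a$,
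$$u_\lambda\bar v_\mu=\p_b(u_\lambda\bar V)-(\p_bu_\lambda)\bar V-u_\lambda\p_a\bar V.$$
We have $\|u_\lambda\|_{L^2_aL^\infty_b}\lesa D_\lambda$, $\|V\|_{L^\infty}\lesa\mu^{-1/2}x_\mu$, and $\|\p_aV\|_{L^2_tL^\infty_x}\lesa\mu^{-1/2}D_\mu$. This gives the bound with the factor $\mu^{-1/2}$, again in $L^2_aL^\infty_b$.

Alternatively, the integrals of the last two terms, and the boundary term at $t=0$, are bounded by $\mu^{-1}(D_\lambda x_\mu+x_\lambda D_\mu)$ in $L^1_aL^\infty_b$. The product $u_\lambda\bar V$ obeys the same bound in $L^2\cap L^\infty_tL^1_x$, as $\|V\|_{L^2_bL^\infty_a}\lesa D_\mu/\mu$. On both spaces $P_\xi$ maps into $\cY'$ with norm $\lesa\xi^{1/2}$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Write $\phi=\phi^{(0)}+\phi^{(1)}+\phi^{(2)}$. Here $\phi^{(0)}$ is the free massless wave with data $(\phi_0,\phi_1)$, while $\p_a\p_b\phi^{(1)}=\Re(u\bar v)$ and $\p_a\p_b\phi^{(2)}=-m^2\phi$ with zero data. Let $Q_\xi=\|P_\xi\nabla_{t,x}\phi^{(1)}\|_{\cY'}$. The norm of $\cY$ controls integrals over characteristic triangles, so Gronwall's inequality gives $\|P_\xi\phi^{(2)}\|_{L^\infty}\lesa\|P_\xi(\phi^{(0)}+\phi^{(1)})\|_\cY$. Hence
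\begin{equation}\label{phiQ}
\|P_\xi\phi\|_\cY+\xi^{-\frac12}\|P_\xi\phi\|_{L^\infty}\lesa c_\xi\xi^{-r}+\xi^{-1}Q_\xi.
\end{equation}
Set $B=N^{2\sigma_*}$. Then $N^{1/2}\le B\le N$ and $N^{2\sigma}\le B$. The definition of $\sigma_*$ gives
\begin{equation}\label{key}
B^{2\sigma}\le N^{1-\sigma}.
\end{equation}
We make the bootstrap assumption
\begin{equation}\label{boot}
Q_\xi\le q_\xi:=N^{2\sigma}+B^{2\sigma}\xi^\sigma+\xi^{\frac12}\qquad\text{for all }\xi.
\end{equation}

Let $\lambda\ge N$. By (\ref{phiQ}) and (\ref{key}),
$$\omega_\lambda\lesa c_\lambda\lambda^{-\sigma}+(N/\lambda)^{\frac12},\qquad \|P_{\le\lambda}\phi\|_{L^\infty}\lesa B+\lambda^{\frac12-\sigma}.$$
Lemmas \ref{energy} and \ref{leak} now give
\begin{equation}\label{psienv}
\|P_{\le\lambda}\psi\|_\cX\lesa x_\lambda+\sum_{\mu>\lambda}\omega_\mu x_\mu\lesa x_\lambda+\sum_\mu c_\mu^2\lesa x_\lambda.
\end{equation}
By the Dirac equation and Lemma \ref{energy}, we may apply Lemma \ref{bil1} with
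\begin{equation}\label{Dlam}
D_\lambda=(1+\|P_{\le\lambda}\phi\|_{L^\infty})x_\lambda+\lambda^{\frac12}\sum_{\xi>\lambda}\|P_\xi\phi\|_\cY\,x_\xi\lesa Bx_\lambda+\lambda^{\frac12}.
\end{equation}

We sum the bounds of that lemma in $\p_a\phi^{(1)}=\Re I_b(u\bar v)$. The estimate of $\p_b\phi^{(1)}$ is symmetric. Let $\xi'=\max(\xi,N)$ and $\epsilon_N=\sup_{\lambda\ge N}c_\lambda$. Only $\lambda,\mu\lesa\xi'$ and $\lambda\approx\mu\gg\xi'$ contribute. The first group gives $O(x_N^2)$ if $\xi\le N$, and otherwise at most
$$x_\xi\sum_{N\le\mu\lesa\xi}x_\mu\min(1,B\mu^{-\frac12})+x_\xi\log\xi+\xi^{\frac12}N^{-\frac12}x_N\lesa\epsilon_N(B^{2\sigma}\xi^\sigma+\xi^{\frac12}).$$
The second group gives at most
$$\sum_{\lambda\ge\xi'}\Big(x_\lambda^2\min\Big(1,\frac{B\xi^{1/2}}\lambda\Big)+\xi^{\frac12}\lambda^{-\frac12}x_\lambda\Big)\lesa\epsilon_N(B^{2\sigma}\xi^\sigma+\xi^{\frac12}).$$
Thus $Q_\xi\lesa\epsilon_Nq_\xi$. Since $\epsilon_N\to0$, we can fix $N$ so that this improves (\ref{boot}). By continuity in time, (\ref{boot}) and (\ref{psienv}) hold on $[0,T_0]$. In particular $\psi$ is bounded in $H^{-\sigma}$.

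It remains to show that $\sum_\xi\xi^{2r-2}Q_\xi^2$ is bounded, since $\phi^{(2)}$ is then controlled by the energy inequality. Constants may now depend on $N$. For $r<\frac12$ the bound follows from (\ref{boot}). For $r\ge\frac12$, (\ref{phiQ}) and (\ref{Dlam}) give $D_\lambda\lesa x_\lambda\log(2\lambda)$, so Lemma \ref{bil1} gives $Q_\xi\lesa x_\xi\log(2\xi)$. This suffices if $r<1-\sigma$. If $r=1-\sigma$, it shows that $\sum_\xi\|P_\xi\phi\|_{L^\infty}\lesa1$. The logarithms then disappear, and $Q_\xi\lesa c_\xi\xi^\sigma$.
\end{proof}

\section{Finite Time Blow-up}\label{sec-blow}

From now on $m=0$. We also take $M=0$, since adding $M$ to $\phi$ on a bounded region gives the general case. Fix $\sigma\in(\sigma_*,\frac12)$. Choose in turn
$$\delta_0\ll\sigma-\sigma_*,\qquad\delta_1\ll\delta_0,\qquad n=\lceil8/(\delta_0\delta_1)\rceil,\qquad\delta_2\ll\delta_1,\qquad\delta_3\ll\delta_2/n.$$
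For a large number $\Phi$ put $L=\Phi^{-\delta_1}$ and $\e=\Phi^{-\delta_3}$. Let $L_+,\e_+$ be the corresponding numbers for $\Phi_+=\Phi^{1+\delta_0}$.

For any $G$, the pair $\psi=0$, $\phi=G(b)$ is a solution. Given constants $C_j$, we call $(G,b_0)$ \emph{$\Phi$-admissible} if $G$ is smooth on $(-\infty,b_0+2L]$, vanishes for $b\le\frac12+L$, and satisfies
\begin{equation}\label{adm}
|\p^jG|\le C_j\Phi L^{-3j},\qquad\sup_{|b-b_0|\le2L}|\p^jG|\le C_j(\e L)^{-j},\qquad\Big|\int_{-\infty}^{b_0}G\,db\Big|\ge\Phi L^2
\end{equation}
for all $j\ge0$. So $G$ is large before $b_0$ and small near $b_0$.

On a rectangle in the $(a,b)$ plane we measure solutions by
\begin{equation}\label{dist}
\|(u,\p_a\phi)\|_{L^2_aL^\infty_b}+\|(v,\p_b\phi)\|_{L^2_bL^\infty_a}+\|\phi\|_{L^\infty}.
\end{equation}
The \emph{future data} are $(u,\phi)$ on the top side, where $b$ is largest, and $(v,\phi)$ on the right side, where $a$ is largest. We measure them in $L^2\times H^1$.

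\begin{proposition}\label{cycle}
There are $c,C_*>0$ such that for every $N$ there is a sequence $(C_j)$, which may be enlarged at will, with the following property. Let $\Phi$ be sufficiently large, $2\le b_0\le3$, and $(G,b_0)$ be $\Phi$-admissible. Then there are a $\Phi_+$-admissible pair $(G_+,b_0+L)$, a number $\Phi^{-1}\le a_e\le\Phi^{-c}$, and a piecewise smooth $(\psi^0,\phi^0)$ on $\mathcal Q=[0,a_e]\times[-2,b_0+L+2L_+]$ such that:
\begin{enumerate}
\item[(a)] Up to errors $\Phi^{-N}$ in $C^1$, $(\psi^0,\phi^0)$ solves (\ref{null}), and equals $(0,G)$ near $a=0$ and $(0,G_+)$ on $a=a_e$.
\item[(b)] For $b\le\frac12$, up to the same errors, $v^0=\phi^0=0$ and $u^0=u^0(a)$, where $\|u^0\|_{H^{-\sigma}}\le\Phi^{-c}$.
\item[(c)] Let $b^*\ge b_0+L$. Suppose that a smooth solution on $\mathcal Q\cap\{b\le b^*\}$ has future data within $\sfd\le\Phi^{-C_*}$ of those of $(\psi^0,\phi^0)$. Then it is within $\Phi^{C_*}(\sfd+\Phi^{-N})$ of $(\psi^0,\phi^0)$ in the norm (\ref{dist}).
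\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Take $\sigma_*<\sigma<-s$, and $N$ so large that $(N-C_*-2)(1+\delta_0)>N$. Let $\Phi_1$ be large, $b_1=2$, and let $G_1$ be $\Phi_1$ times a fixed nonnegative bump function supported in $[1,\frac32]$. Iterating Proposition \ref{cycle} gives $\Phi_\ell$-admissible pairs $(G_\ell,b_\ell)$ with $b_\ell\le3$. We place the approximate solutions side by side on intervals $a_\ell\le a\le a_{\ell+1}$, with $a_1=0$ and $a_\ell\le1$.

Fix $\ell_*$ and put $b^*=b_{\ell_*+1}$. Keep the first $\ell_*$ approximate solutions. Extend them by $(0,G_1)$ for $a\le0$ and by $(0,G_{\ell_*+1})$ for $a\ge a_{\ell_*+1}$. On $[-3,2]\times[-2,b^*]$ choose smooth future data which agree with this approximate solution for $a\ge a_{\ell_*+1}$. We may take them within $O(\Phi_\ell^{1-N})$ of it on $[a_\ell,a_{\ell+1}]$, and within $O(\Phi_1^{1-N})$ for $a\le0$.

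These data determine a smooth solution on the whole rectangle. Indeed, the local problem is solved by iteration. The charge identity bounds $\iint|uv|$, hence $\|\phi\|_{L^\infty}$, and hence $\|\psi\|_{L^\infty}$. The solution equals $(0,G_{\ell_*+1})$ for $a\ge a_{\ell_*+1}$.

Let $\sfd_\ell$ be the error in the future data for the $\ell$th rectangle. By (a) and (c),
$$\sfd_\ell\lesa\Phi_\ell^{1-N}+\Phi_{\ell+1}^{C_*}(\sfd_{\ell+1}+\Phi_{\ell+1}^{-N}).$$
So $\sfd_\ell\le\Phi_\ell^{2-N}$ by downward induction, and the errors in the norm (\ref{dist}) are summable uniformly in $\ell_*$. For $a\le0$ the approximate spinor is zero, and the charge identity bounds the error directly.

Now restrict the solution to $t=0$ and extend the data smoothly. By (b), we obtain smooth data with support in a fixed interval, bounded in $H^{-\sigma}\times H^1\times L^2$ uniformly in $\ell_*$. By (\ref{adm}), $|G_{\ell_*+1}|\gtrsim\Phi L^2$ on an interval of length $\gtrsim L^5$, where $\Phi=\Phi_{\ell_*+1}$. Since $\phi=G_{\ell_*+1}(b)$ for $1\le a\le2$, finite speed of propagation gives
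$$\sup_{0\le t\le4}\|\phi(t)\|_{L^2}\gtrsim\Phi L^{\frac92}\to\infty\qquad\text{as }\ell_*\to\infty.$$
A subsequence of the data converges in $\mathcal H^{s,r}$, to a limit in $H^{-\sigma}\times H^1\times L^2$. If the solution with the limiting data existed on $[0,4]$, continuous dependence would contradict the last display. Its lifespan is therefore at most $4$, and by the local theory its norm becomes infinite.
\end{proof}

\section{Wave Packets}\label{sec-packet}

In the rest of the paper everything depends on $\Phi\to\infty$, and all parameters are bounded by fixed powers of $\Phi$. The letter $C$ denotes absolute constants. We write $A\prec B$ if $|A|\lesa_\gamma\Phi^\gamma B$ for every $\gamma>0$, uniformly in the remaining parameters. A term $O(B)$ is understood in this sense.

For functions, $\prec$ refers to every seminorm of the relevant space, which is $\mathcal S$ or $C_b^\infty$. Derivatives in $b$ are included at a stated time scale $\varrho(b)\le1$. Thus $g\prec E$ means $\varrho^j\p_b^jg\prec E$ pointwise for all $j$. We allow $\varrho=0$, in which case no $b$-derivatives are taken. A quantity is \emph{negligible} if it is $\prec\Phi^{-N}$ for every $N$, and all equations below hold up to negligible errors.

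We say that a map $F$ \emph{has gain} $\Phi^{-c}$, $c>0$, if $F(x)\prec\Phi^{-c}$ for $x\prec1$, and $F(x)-F(x')\prec\Phi^{-c}\delta$ when also $x-x'\prec\delta$. A seminorm of $F(x)$ may depend on higher seminorms of $x$.

\begin{lemma}\label{fix}
If $F$ has gain $\Phi^{-c}$, then $x=F(x)$ has a solution $x\prec\Phi^{-c}$, which is unique up to negligible terms. Changing $F$ by $O(\delta)$ changes $x$ by $O(\delta)$.
\begin{proof}
The iterates $x_N=F^N(0)$ satisfy $x_{N+1}-x_N\prec\Phi^{-c(N+1)}$. Take $x=x_{N(\Phi)}$, where $N(\Phi)\to\infty$ sufficiently slowly. The other statements follow by iterating the difference estimate.
\end{proof}
\end{lemma}

Since $x$ is a finite iterate, it depends continuously on any parameters on which $F$ does. The maps below are built from products, compositions and integrals. Their difference estimates follow from the same computations as their bounds.

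The substitution $(u,v)\mapsto(\bar u,-\bar v)$ preserves the Dirac equation and reverses the sign of $\Re(u\bar v)$. We may therefore consider only positive frequencies, provided we allow $\p_a\p_b\phi=\iota\Re(u\bar v)$ with $\iota=\pm1$.

Let $\zeta$ be a dilate of a fixed cutoff, equal to $1$ on $|z|\le\e^{-1/20}$ and supported in $|z|\le2\e^{-1/20}$. Put $R(\eta)=(1+\e\eta\zeta(\eta))^{-1}$ and $\omega(\eta)=\eta^2R(\eta)$, so that $\omega''=2+o(1)$. Fix an interval $\mathcal J\ni b_*$, a frequency $P\ge1$, a coupling $\kappa>0$, a number $y_*$, and a real \emph{reference field} $g(b)$. Define
$$y=y_*+\int_{b_*}^bg^2,\qquad T=\frac{\e^2y}P,\qquad Y=P\jT,\qquad d=\frac Y{\e P^2},\qquad z=\frac{a-y/P^2}d.$$
A \emph{packet} is a triple of the form
\begin{equation}\label{packet}
\begin{split}
u&=(\kappa\e)^{\frac12}Pe^{i(Pa+y/P)}U(\jT z),\qquad\widehat U(\eta)=e^{i\jT\theta(\eta)}A(\eta),\qquad\theta=\frac{T\omega}{\jT}+\beta,\\
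v&=(\kappa\e)^{\frac12}e^{i(Pa+y/P)}\big[R(D)(g+\zeta W)U\big](\jT z),\\
\phi&=g+W,\qquad W=f(a)-\iota\int_{b_f}^b\int_a^\infty\Re(u\bar v).
\end{split}
\end{equation}
Here $U$, $A$ and the real function $\beta$ also depend on $b$, the Fourier transform is unitary, and $\zeta=\zeta(z)$. The packet has centre $y/P^2$, width $d$ and charge $\kappa P\|A\|_{L^2}^2$. The jump in $\phi$ across it, from left to right, has $b$-derivative
$$S(b)=\iota\int_\RR\Re(u\bar v)\,da.$$

\begin{lemma}\label{lem-packet}
Let $\Lambda\ge\max(\e^{-1},|\mathcal J|)$ and $\kappa\le\Lambda^{-C_0}$, where $C_0$ is a large absolute constant. Suppose that, for some positive function $E(b)$,
\begin{equation}\label{H}
g\prec E,\qquad Y(b_*)+\Big|\int_{b_*}^bE^2\Big|\prec\Lambda Y(b),\qquad\e\varrho E^2\prec Y.
\end{equation}
Let $A_*\prec1$ in $\mathcal S$ and $\beta_*\prec\kappa\Lambda$ in $C_b^\infty$. Suppose either that $f=0$ and $b_f=\min\mathcal J$, or that $b_f=b_*$ and $f\prec\kappa\Lambda Y^{1/2}$ as a function of $z$ on $|z|\le\e^{-1/2}$, for each $b$.

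Then there is a packet solving (\ref{null}), with the sign $\iota$, such that $(A,\beta)(b_*)=(A_*,\beta_*)$. It satisfies
\begin{equation}\label{pbounds}
\begin{split}
&A-A_*,\quad\beta,\quad Y^{-\frac12}W\ \prec\ \kappa\Lambda^C\qquad(\text{with }W\text{ on }|z|\le\e^{-\frac12}),\\
&S=\iota\kappa g\int R|A_*|^2d\eta+O\big(\kappa^2\Lambda^C(E+Y^{\frac12})\big).
\end{split}
\end{equation}
If $g$ changes by $O(\delta E)$ and $A_*$ by $O(\delta)$, then $A-A_*$, $\beta$, $\zeta W$ and the error in $S$ change by $\delta$ times these bounds. If $Y$ varies by a factor at most $\Lambda$ on a subinterval, then $(A,\beta,W)$ at an endpoint are data of the second kind there, with $\Lambda^C$ in place of $\Lambda$.
\end{lemma}

\begin{proof}
Write $W$ for $\zeta W$ when it acts as a multiplier. Functions of the form $e^{i\jT\theta}A$ are negligible where $\zeta(\eta)\ne1$. So $\p_av=i(g+W)u$ holds automatically, and the equation for $u$ becomes
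$$\p_bU=iT'\omega(D)U+iP^{-1}\big[g(WR+RW)+WRW\big]U.$$
Multiplication by $W(z)$ acts on $A$ as
$$W^\theta A(\eta)=\frac1{\sqrt{2\pi}}\int\widehat W(\xi)\exp\Big(-i\xi\int_0^1\theta'\big(\eta-\tfrac{t\xi}{\jT}\big)dt\Big)A\big(\eta-\tfrac\xi{\jT}\big)\,d\xi.$$
This is a smooth function of $\jT^{-1}\in[0,1]$ with values in $\mathcal S$, of size $\Lambda$ times that of $W$. Its value at $0$ is $W(-\theta')A$. We therefore impose
\begin{align*}
\p_b(\jT\beta)&=P^{-1}\zeta(\eta)R(\eta)(2gW+W^2)(-\theta'(\eta)),\\
\p_bA&=iP^{-1}\big[g(W^\theta R+RW^\theta)+W^\theta RW^\theta-R\cdot(2gW+W^2)(-\theta')\big]A.
\end{align*}
The bracket in the second equation gains a factor $\jT^{-1}$.

Suppose that $W\prec\delta Y^{1/2}$ with $\delta\le1$. By (\ref{H}) we have $Y(b')\prec\Lambda Y(b)$ for $b'$ between $b_*$ and $b$. By Cauchy-Schwarz,
$$\Big|\int_{b_*}^bE\Big|\prec\Lambda Y^{\frac12},\qquad\Big|\int_{b_*}^bEY^{-\frac12}\Big|\prec\Lambda^C.$$
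Integrating the two equations gives $\beta,\,A-A_*\prec\Lambda^C(\delta+\kappa)$.

We next estimate $W$. If $|T|\le1$, then $U\prec1$ in $\mathcal S$. If $|T|\ge1$, then $|\theta''|\approx1$ on $\RR$, and stationary phase gives
\begin{equation}\label{stat}
U(\jT z)=\jT^{-\frac12}e^{i\jT\Sigma(z)}A^\sharp(z),\qquad-\theta'(\Sigma'(z))=z.
\end{equation}
The map $A\mapsto A^\sharp$ and its inverse are uniformly bounded on $\mathcal S$, and depend smoothly on $\theta$ and $\jT^{-1}$. In both cases
$$\Re(u\bar v)=\kappa d^{-1}F(z),\qquad F\prec E+\delta\Lambda^CY^{\frac12}\quad\text{in }\mathcal S.$$

Consider the contribution of a time $b'$ to $W(\cdot,b)$ on $|z|\le\e^{-1/2}$. If $Y(b')/Y(b)\notin[\frac14,4]$, then the two centres are $\gtrsim\e^{-1}\max(d(b),d(b'))$ apart, since $|y(b)-y(b')|\ge\e^{-2}|Y(b)-Y(b')|$. The contribution is then constant in $z$ up to negligible terms, and it is negligible if $b'<b$. If instead $d(b')\approx d(b)$, derivatives in $z$ cost nothing. So only times with $Y(b')\prec\Lambda Y(b)$ matter, and (\ref{H}) gives $W\prec\kappa\Lambda^CY^{1/2}$. The same argument applies to the integral over any subinterval of such times, which proves the last statement of the lemma.

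The last condition in (\ref{H}) gives $\varrho^j\p_b^j(y/P^2)\prec d$ and $\varrho^j\p_b^jT\prec\e\jT$ for $j\ge1$. Hence differentiating the equations preserves all these estimates.

In the unknowns $\kappa^{-1/2}(\beta,A-A_*)$ and $\kappa^{-3/4}Y^{-1/2}\zeta W$ we have obtained a map with gain $\kappa^{1/4}\Lambda^C$. Lemma \ref{fix} provides the packet, and the estimates above then give the first line of (\ref{pbounds}). The second follows from Plancherel's identity,
$$S=\iota\kappa\Re\int A\,\overline{R(g+W^\theta)A}\,d\eta.$$
Finally, changing $g$ by $O(\delta E)$ changes $y$ by $O(\delta\Lambda Y)$. So the centre changes by $O(\delta\Lambda^Cd)$ and $T$ by $O(\delta\Lambda^C\jT)$. The difference estimates follow.
\end{proof}

We always cut packets off to $|z|\le\e^{-1/20}$, which is a negligible change. By uniqueness, a packet at a time $b\ge b_*$ depends only on $g$ at earlier times. If $b_f=b_*\ge b$, it depends only on $g|_{[b,b_*]}$.

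\section{The Approximate Solution}\label{sec-approx}

In this section we prove parts (a) and (b) of Proposition \ref{cycle}. The change of variables
\begin{equation}\label{scale}
b\mapsto(b-b_0)/L,\qquad(u,v,\phi)\mapsto(L^{\frac12}u,Lv,L^{\frac12}\phi)
\end{equation}
preserves (\ref{null}). In the new variables $G$ is defined on $[b_s,2]$, where $|b_s|\le5/L$. It satisfies $\p^jG\prec\Phi L^{-2j}$, and $\p^jG\prec\e^{-j}$ on $|b|\le2$.

\subsection{Parameters}
Let
$$j_*=\frac1{4\sigma_*}=\frac{\sigma_*}{1-\sigma_*}=0.640\ldots,\qquad k=\frac1{\e L},\qquad\tau=\e^{-\frac1{10}}L,\qquad I=\int_{b_s}^{-\tau}G\,db.$$
By (\ref{adm}), $|I|=\Phi^{1+O(\delta_1)}$. Set
\begin{gather*}
J=\Phi^{j_*},\qquad\mu=k^{\frac12}\Phi^{\frac12+\delta_0},\qquad\lambda=J^2/k,\qquad\nu=\Phi^{1+j_*+5\delta_0},\\
y_0=\Phi^{2+3\delta_0},\qquad w=y_0/\nu^2=\Phi^{-2j_*-7\delta_0},\qquad D=\Phi^{-\delta_0},\\
\kappa_p=\Phi^{-\delta_2},\qquad\kappa_\lambda=\kappa_p\mu^2/J^2,\qquad\kappa_\nu=J/|I|.
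\end{gather*}
Thus $\kappa_\lambda\le\Phi^{-0.28}$ and $\kappa_\nu\le\Phi^{-0.35}$.

Let $\cI(z)=\sum_{l\ge0}z^l/l!^2=I_0(2\sqrt z)$ and $K_i=i\kappa_p$. Choose $i_*$ so that $K=K_{i_*}$ satisfies
$$\mu\cI(K)\approx\Phi_+L^{\frac34}.$$
Then $K\approx\log^2\Phi$. We construct the solution up to the time $b_e=1+1/K$.

The $a$-interval consists of $i_*$ cells of length $4D$, so $a_e\le\Phi^{-\delta_0/2}$. After a translation in $a$, each cell consists of the four layers in the table below. Fix $A_0=\widehat U_0\in\mathcal S$ with $\|A_0\|_{L^2}=1$. The numbers $\mu_i\approx\pm\mu$ are defined in the next subsection.
$$\begin{array}{l|c|c|c|c|c|c}
\text{packet}&\text{layer}&P&\kappa&\iota&y_*&A_*\\\hline
\text{compensator}&[-3D,-D]&\lambda&\kappa_\lambda&-1&y_0&\sqrt{\alpha_i}A_0\\
\text{incoming}&[-D,-w]&\lambda&\kappa_\lambda&1&-J^2\tau&(\mu_i/\mu)A_0\\
\text{mirror}&[-w,w]&\nu&\kappa_\nu&-\operatorname{sgn}I&y_0&\sqrt{\alpha_i'}A_0\\
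\text{outgoing}&[w,D]&\mu_i^2/k&\kappa_p&1&-\mu_i^2\tau&\widehat U_i
\end{array}$$
In each case $b_*=-\tau$, $\beta_*=0$ and $f=0$. The incoming packet is used for $b\le\tau$, and the outgoing packet for $b\ge-\tau$. The compensator and the mirror are translated so that at $b=-\tau$ they are centred in their layers. We take $\Lambda=\e^{-C}$ for outgoing packets and $\Lambda=L^{-C}$ for the others.

All reference fields will be $\prec\Phi_+$. The compensator and the mirror then satisfy (\ref{H}) with $E=\Phi_+$ and $Y\approx\e^2y_0$, and they move by much less than their widths. For these two packets (\ref{pbounds}) reads
\begin{equation}\label{frozen}
S=\iota\kappa g\int R|A_*|^2+O(\Phi^{0.45}).
\end{equation}
The mirror has width $d\approx\e w$. The other two packets stay within $o(D)$ of $a=0$, and they meet the lines $a=\pm w$ only when $|b|\le\tau$.

The mirror will lower the field from $J$ to $\mu_i$. The compensator cancels the much larger jump made by the incoming packet.

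\subsection{The model system}
For $b>\tau$ the field $g_i$ to the right of the $i$th cell will approximately solve $\p_b(g_i-g_{i-1})=\kappa_pg_i$. Let $i_l=\lfloor l\sqrt K/\kappa_p\rfloor$ for $0\le l\le n$, and define
$$\fg_i(b)=\mu\sum_{l:\,i_l<i}c_l\,\cI\big((K_i-K_{i_l})b\big),\qquad\mu_i=\fg_i(0),\qquad E_i(b)=\mu\cI(K_ib).$$
Here $c_0=1$, and $(c_1,\dots,c_n)$ lies in a small fixed ball about the point $c_l^0=\binom nl(-e)^l$. Since $e$ is transcendental, no partial sum of the $c_l^0$ vanishes. Hence $|\mu_i|\approx\mu$.

We have $(z\cI')'=\cI$ and $\cI'\le\cI$. It follows that, for $0\le b\le2$ and every $j$,
\begin{equation}\label{model}
\p_b(\fg_i-\fg_{i-1})=\kappa_p\fg_i+O(\kappa_p^2E_i),\qquad\p^j\fg_i\prec E_i\prec\sum_{j'\le2n}|\p^{j'}\fg_i|,
\end{equation}
where $\fg_0=0$. For the lower bound, apply to $\fg_i$ the product of the operators $\p_bb\p_b-(K_i-K_{i_l})$ over $l\ge1$ with $i_l<i$. The result is $E_i\prod K_{i_l}$.

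The function $E_i$ changes by a bounded factor on intervals of length $1/K$. By (\ref{model}), $[0,2]$ splits into $O(1)$ intervals, on each of which one derivative of $\fg_i$ of order at most $2n$ is $\succ E_i$. The standard sublevel set estimate gives
\begin{equation}\label{sub}
|\{b:|\fg_i|\le\vartheta E_i\}|\prec\vartheta^{\frac1{2n}},\qquad bE_i(b)^2\prec\int_0^b\fg_i^2.
\end{equation}
For the second bound we also use that $|\fg_i|\approx\mu$ when $b\le K^{-2}$.

\subsection{Forming the mirrors: $b\le-\tau$}
Take $\varrho=\e L^2$ and
$$E_-(b)=J+L^{-1}\|G+J\|_{L^2[b,0]}.$$
Then $G+J\prec E_-$. This is clear for $b\ge-1$. For $b\le-1$ and any $\gamma>0$, the function $G+J$ on $[b,b+L^2\Phi^{-\gamma}]$ is, up to an error bounded with any given number of derivatives, a polynomial of bounded degree. All norms on such polynomials are equivalent.

If $g=G+J+O(\Phi^{-1/20}E_-)$, then the incoming packet has $|y|\approx\|G+J\|_{L^2[b,0]}^2$. So it satisfies (\ref{H}) with $E=E_-$.

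Number the $3i_*$ packets from left to right. Their reference fields $g^{(l)}$ must satisfy
\begin{equation}\label{chain}
g^{(l)}(b)=G(b)+\sum_{l'\le l}\int_{b_s}^bS^{(l')}.
\end{equation}
We also require that, at $b=-\tau$, the reference field equals $J$ for each incoming packet and $\mu_i$ for the $i$th mirror. Write $\mathbf S=\int_{b_s}^{-\tau}S$ and $\mu_0=G(-\tau)$. These requirements are equivalent to
\begin{gather*}
g^{(l)}(b)=G(b)-G(-\tau)+z_l-\sum_{l'\le l}\int_b^{-\tau}S^{(l')},\\
\mathbf S^{\rm comp}+\mathbf S^{\rm in}=J-\mu_{i-1},\qquad\mathbf S^{\rm mir}=\mu_i-J,
\end{gather*}
where $z_l$ equals $J-\mathbf S^{\rm in}$, $J$ and $\mu_i$ for the three packets of the $i$th cell.

Let $\mathfrak a=\int R|A_0|^2$. As unknowns we take
$$\Phi^{\frac1{20}}(g^{(l)}-G-z_l)/E_-,\qquad\Phi^{-\frac45}z^{\rm comp},\qquad\Phi^{\frac1{50}}(\alpha_i-\mu_i^2/\mu^2),\qquad\Phi^{\frac1{50}}(\alpha_i'-1/\mathfrak a).$$
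By (\ref{pbounds}) and (\ref{frozen}), every $S^{(l)}$ is $\prec\Phi^{-1/10}E_-$. Up to relative errors $\Phi^{-1/25}$,
$$\mathbf S^{\rm comp}=-\kappa_\lambda\alpha_i\mathfrak aI,\qquad\mathbf S^{\rm in}=\kappa_\lambda(\mu_i/\mu)^2\mathfrak aI,\qquad\mathbf S^{\rm mir}=-\alpha_i'\mathfrak aJ.$$
Moreover $J\le\Phi^{-1/15}\kappa_\lambda|I|$ and $\kappa_\lambda|I|\le\Phi^{0.72}$. The sums and integrals cost only $\Phi^{O(\delta_1)}$. So the equations define a map with gain, and Lemma \ref{fix} solves them. We obtain $z^{\rm comp}\prec\Phi^{0.72}$.

We can now prove (b). The source $\Re(u\bar v)$ is linear in $g$ and $\zeta W$. On the initial interval where $G=0$, any bound on these fields is therefore improved by a power of $\Phi$ through (\ref{chain}) and (\ref{packet}). So they are negligible there, as are $v$ and $\p_bu$. Each packet has squared $H^{-\sigma}$ norm $\prec\kappa P^{1-2\sigma}$, and
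$$\kappa_\lambda\lambda^{1-2\sigma}\le\Phi^{1-\sigma/\sigma_*+O(\delta_0)},\qquad\kappa_\nu\nu^{1-2\sigma}\le\Phi^{-2(1+j_*)(\sigma-\sigma_*)+O(\delta_0)}.$$
Summing over the cells and undoing (\ref{scale}) gives (b). This is the only place where we need $\sigma>\sigma_*$.

\subsection{Crossing the mirrors: $|b|\le\tau$}
Take $\varrho=L$, and write $t=b/L$. We look for reference fields of the form $g(-\tau)+O(L^{1/2}\mu)$, and for $U_i=U_0+O(\e^{1/4})$. The incoming and outgoing packets then satisfy (\ref{H}) with $E=J$ and $E=\mu$ respectively.

For both of them $y/P=kb+O(L^{1/3})$, so $T=\e t+O(L^{1/3})$. Also $Pw\le\Phi^{-\delta_0}$. By (\ref{packet}) and the identity $J^2\kappa_\lambda=\mu^2\kappa_p$, their traces are
\begin{equation}\label{traces}
\begin{split}
v^{\rm in}(-w,b)&=\mu_i(\kappa_p\e)^{\frac12}e^{ikb}\big(U_0(-t)+O(\e^{\frac12})\big),\\
v^{\rm out}(w,b)&=\mu_i(\kappa_p\e)^{\frac12}e^{ikb}\big(U_i(-t)+O(\e^{\frac12})\big),
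\end{split}
\end{equation}
with errors in the Schwartz class in $t$.

We solve (\ref{null}) directly in the rectangle $|a|\le w$, $|b|\le\tau$. The data on $a=-w$ come from the incoming packet, and those on $b=-\tau$ from the mirror. By (\ref{stat}), the latter are
$$u=u_0(a)=e^{i\Theta(a)}F(z),\qquad\phi=\phi(-w,-\tau)+f_0(a),\qquad|\Theta'|\approx\nu.$$
Here $z=a/d$ and $F\prec\Phi^{2j_*+6\delta_0+O(\delta_1)}$ in $\mathcal S$. Also $f_0\prec J_1:=J\Phi^{2\delta_0}$ in $C_b^\infty$.

Consider sums
$$\sum_le^{i(l\Theta+l'kb)}F_l(z,t),$$
with $l+l'=1$ for $u,v$ and $l+l'=0$ for $\phi$. We require the $F_l$ to be bounded with all derivatives, and to decay rapidly in $l$, in $z$ if $l\ne0$, and in $t$ if $l'\ne0$. The products in (\ref{null}) respect these classes. So does integration from $a=-w$ or from $b=-\tau$. Indeed, a non-oscillating term is integrated directly. An oscillating term is integrated by parts repeatedly, with a gain of $(\nu d)^{-1}$ or $(kL)^{-1}=\e$ each time, and the lower limit contributes a negligible term.

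Put $\phi_0=\phi(-w,b)+f_0(a)$, and write $u=u_0+u_1$, $v=v(-w,b)+v_1$, $\phi=\phi_0+\phi_1$. The equations become
$$u_1=i\int\phi v\,db,\qquad v_1=i\int(\phi_0u_0+\phi_1u_0+\phi u_1)\,da,\qquad\phi_1=\Re\iint u\bar v\,da\,db.$$
The term $\phi_0u_0$ oscillates, so its integral is $\prec J_1|F|/\nu\le\Phi^{0.3}$. For the other terms we use
$$w|F|\prec\Phi^{-\delta_0+O(\delta_1)},\qquad wJ_1^2=\Phi^{-3\delta_0},\qquad wJ_1\mu\le\Phi^{-\frac1{10}}.$$
In the unknowns $u_1/(J_1\mu)$, $v_1/\mu$, $\phi_1/\mu$ we therefore have a map with gain. Its solution satisfies
\begin{equation}\label{thin}
u_1\prec J_1\mu,\qquad v_1,\ \phi_1\prec\Phi^{-\delta_0/2}\mu.
\end{equation}

On $a=w$ only the terms with $l=0$ survive. So $v(w,b)$ has the first form in (\ref{traces}), and $\phi(w,b)$ is smooth at scale $L$. On $b=\tau$ only the terms with $l'=0$ survive. So $u=e^{i\Theta}\widetilde F(z)$, with $\widetilde F-F\prec J_1\mu\le\Phi^{-1/10}\Phi^{2j_*}$, and $\phi$ is a smooth function of $z$. By inverting (\ref{stat}), we obtain data of the second kind in Lemma \ref{lem-packet} at $b_*=\tau$. They have the same $y_*$ and $\beta_*$ as before, and $f=\phi(\cdot,\tau)-\phi(w,\tau)$. These data define the mirror packet for $b\ge\tau$.

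It remains to match the layers. The reference fields of the compensator and the incoming packet are obtained by adding $\int S$ to the preceding field, as in (\ref{chain}). For the outgoing packet we require $g+W(w,\cdot)=\phi(w,\cdot)$ and $v^{\rm out}(w,\cdot)=v(w,\cdot)$.

By (\ref{pbounds}), (\ref{frozen}) and (\ref{thin}), each layer contributes $O(\mu)$ to the $b$-derivative of the field. Summing over the cells and integrating gives
$$i_*\tau\mu\le L^{\frac14}\cdot L^{\frac12}\mu.$$
By (\ref{traces}), the condition on $v$ has the form $U_i=U_0+O(\e^{1/2})$. Its dependence on the normalised reference fields carries a factor $L^{1/2}\e^{-C}$. So Lemma \ref{fix} applies to all cells simultaneously, and gives
\begin{equation}\label{exit}
g_i(\tau)=\mu_i+O(L^{\frac12}\mu),\qquad\int R|\widehat U_i|^2=1+O(\e^{\frac12}).
\end{equation}
Here $g_i$ denotes the field at the right edge of the $i$th cell, and $g_0=G$.

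\subsection{Amplification: $\tau\le b\le b_e$}
Take $\varrho=\e b$. The incoming layers are now empty, so $\phi$ is a function of $a$ plus a function of $b$ there. Across each other layer the $b$-derivative of $\phi$ increases by $S$.

We look for $g_i=\fg_i+O(\e^{1/4}E_i)$. The other two reference fields in the $i$th cell will differ from their values at $\tau$ by $O(E_i)$. By (\ref{sub}), the outgoing packet satisfies (\ref{H}) with $E=E_i$, and $\e^2bE_i^2\prec Y\prec bE_i^2$. By (\ref{frozen}), the compensator and the mirror have $S\prec\Phi^{-1/25}E_i$. Hence
\begin{equation}\label{rec}
\p_b(g_i-g_{i-1})=\kappa_p\mathfrak a_ig_i+O(\kappa_p^2\e^{-C}E_i),\qquad\mathfrak a_i=1+O(\e^{\frac12}),
\end{equation}
where $\mathfrak a_i$ is the constant in (\ref{exit}). By (\ref{model}), the difference $h_i=g_i-\fg_i$ must solve
$$h_i(b)=h_i(\tau)+G(b)-G(\tau)+\sum_{i'\le i}\int_\tau^b(\kappa_ph_{i'}+e_{i'}),\qquad e_i\prec\kappa_p\e^{\frac12}E_i.$$

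Let $\bar E_i=\mu\cI((1+\frac1K)K_ib)\approx E_i$. The power series of $\cI$ shows that
$$\kappa_p\sum_{i'\le i}\int_0^b\bar E_{i'}\le\frac{1+C\kappa_p}{1+1/K}\,\bar E_i.$$
So the linear part of the equation can be inverted, relative to the weights $E_i$, with a loss of only $CK$. Derivatives are estimated inductively from the equation. We obtain a map with gain, and a solution with $h_i\prec\e^{1/2}E_i$.

Differentiating the error in (\ref{rec}) $j$ times costs $(\e b)^{-j}$. Since $\delta_3\ll\delta_2/n$, induction on $j$ gives
\begin{equation}\label{close}
b^j\p^j(g_i-\fg_i)\prec\e^{\frac12}E_i\qquad\text{for }j\le2n+2.
\end{equation}
In particular (\ref{sub}) also holds for $g_i$.

We have now constructed $(\psi^0,\phi^0)$. Its one-sided derivatives at $b=\pm\tau$ agree up to negligible terms. Indeed, they are determined by $(u,\phi)$ on these lines and by $G$, through repeated integration of (\ref{null}) in $a$.

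\subsection{The new profile}
By (\ref{close}) and the asymptotics of $I_0$,
$$H_c(b):=\frac{g_{i_*}(b)}{\mu\cI(Kb)}\longrightarrow\sum_{l=0}^nc_le^{-l\sqrt b}\qquad\text{in }C^{n+1}[\tfrac12,1],$$
uniformly in $c$. At $c=c^0$ the limit is $(1-e^{1-\sqrt b})^n$. The first $n$ Taylor coefficients of the limit at $b=1$ form an invertible affine function of $(c_1,\dots,c_n)$, by Vandermonde's determinant. Since $H_c$ is continuous in $c$, Brouwer's theorem gives $c=c^0+o(1)$ such that $g_{i_*}$ vanishes to order $n$ at $b=1$. We fix this $c$.

Then $H_c/(b-1)^n$ is bounded away from zero on $[\frac12,1)$. The interval $b\le\frac12$ contributes a power of $\Phi$ less than $\mu\cI(K)$ to the integral of $g_{i_*}$. Therefore
$$\mu\cI(K)\prec\Big|\int_{b_s}^1g_{i_*}\Big|.$$

Undo (\ref{scale}), and call the resulting function $\widetilde G$. Then
$$\p^j\widetilde G\prec\Phi_+L^{\frac14}(\e L^3)^{-j},\qquad\Phi_+L^{\frac54}\prec\Big|\int_{-\infty}^{b_0+L}\widetilde G\Big|.$$
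Near $b_0+L$ the first bound holds with $\e L$ in place of $\e L^3$. As $(L_+/\e L)^n\le\Phi^{-4}$, Taylor's theorem gives
$$\p^j\widetilde G\prec\Phi^{-1}L_+^{-j}\qquad\text{for }|b-b_0-L|\le4L_+.$$

To make the constants independent of those for $G$, we mollify. First set $\widetilde G=0$ for $b\le\frac12+L$, where it is negligible. Take a compactly supported kernel with many vanishing moments. Mollify at scale $\e_+L_+$ on $|b-b_0-L|\le3L_+$, and at scale $L_+^3\ll\e L^3$ elsewhere, and join the two by a cutoff at scale $L_+$. The result $G_+$ is within $\Phi^{-N}$ of $\widetilde G$ in $C^1$. It is $\Phi_+$-admissible, with constants $C_j$ that depend only on the kernel and the cutoff. This proves (a).

\section{Bilinear Estimates and Stability}\label{sec-stab}

It remains to prove Proposition \ref{cycle}(c). A direct energy estimate loses the exponential of a power of $\Phi$. The next lemma avoids this loss for a single packet, even where the field vanishes.

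\subsection{A bilinear estimate}
Let $0<h\le1$, $\kappa\le\Lambda^{-C_0}$, $\Lambda\ge\e^{-1}$, and $b_2-b_1\le\Lambda$. In this subsection $\lesa$ allows factors $\Lambda^C$, and norms are taken in $L^2(\RR\times[b_1,b_2])$ unless indicated. Suppose that
$$(u,v)=e^{i\Theta/h}(A,B),\qquad h\p_bu=iqv,\qquad h\p_av=iqu,$$
where $A,B$ are supported in $|a|\le\Lambda$, $q$ is real, and $\pi=\p_a\Theta\in[\frac12,2]$. Put $\sfc=q/\pi$. We assume that the derivatives of order $j$ of $A,B$ in $a$, and of $q,\pi$ in $(a,b)$, are $\prec\Lambda^{1+j}$, and that
\begin{equation}\label{flow}
\int_{b_1}^{b_2}\sup_a|\p_a(\sfc^2)|\,db\le C\log\Lambda.
\end{equation}
If $h\ge\Lambda^{-1}$, we need only the two equations, the support condition, and the bounds for $u,v,q,\p_bq$.

For a spinor $\chi=(\chi_u,\chi_v)$ let $\cN[\chi]=\Re(\chi_u\bar v+u\bar\chi_v)$. We consider a perturbation $\psi'=(u',v')$ satisfying
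$$h\p_bu'=iqv'+iq'v,\qquad h\p_av'=iqu'+iq'u,\qquad q'=\pm\kappa\varkappa,\qquad\varkappa=\int_a^\infty\!\int_b^{b_2}\cN[\psi'],$$
and $u'(b_2)=0$, all up to errors of size $h^2\fe$ in $L^2$. We also consider a test spinor with
$$h\p_b\chi_u=iq\chi_v,\qquad h\p_a\chi_v=iq\chi_u+hF,\qquad\|\chi_u\|_{L^\infty_bL^2_a}+\|\chi_v\|+\|F\|\le1.$$
The equations are needed only on the support of $(A,B)$, and the norms of $\psi',\chi,q'$ only over an $a$-interval containing it. Put
$$Z=\|\psi'\|+\fe,\qquad Z_0=\|u'\|+\fe+\kappa Z.$$

\begin{lemma}\label{bil2}
We have
$$\Big|\iint\varkappa\,\cN[\chi]\Big|+\sup_b|\varkappa(-\infty,b)|\lesa hZ.$$
If $0<\vartheta,\vartheta_1\le1$ and $|\{b:|q(a,b)|\le2\vartheta_1\}|\le\vartheta^4$ for every $a$, then
$$\Big|\iint\varkappa\,\cN[\chi]\Big|\lesa h\big(\vartheta Z+\vartheta^{-1}\vartheta_1^{-2}Z_0\big).$$
\end{lemma}

\begin{proof}
On the relevant $a$-interval, $\int_a^\infty$ is convolution with a truncated Heaviside function, which is a multiplier of order $-1$. Hence
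\begin{equation}\label{LP}
\iint\varkappa\,\cN[\chi]=\sum_\xi\xi^{-1}\iint P_\xi\cN[\chi]\int_b^{b_2}P_\xi'\cN[\psi'],
\end{equation}
where $P_\xi'$ is a multiplier of size $\lesa1$ at frequency $\xi$.

\medskip\noindent\textbf{$\bullet$ High frequencies.}
The terms with $\xi>\vartheta/h$ contribute $\lesa h\vartheta^{-1}\|\int_b^{b_2}\cN[\psi']\|$. With $\vartheta=1$ this is $\lesa hZ$.

For the second statement only $\int u\bar v'\,db$ needs attention. Split it with a smooth cutoff in $q/\vartheta_1$. The part where $|q|\le2\vartheta_1$ is $\lesa\vartheta^2Z$ by Cauchy-Schwarz. In the other part substitute $v'=(h\p_bu'-iq'v)/(iq)$ and integrate by parts. Since $h\p_bu=iqv$ and $\|q'\|\lesa\kappa Z$, the result is $\lesa\vartheta_1^{-2}Z_0$. If $h\ge\Lambda^{-1}$ these bounds apply to all $\xi$, and the proof is complete.

\medskip\noindent\textbf{$\bullet$ The density equation.}
Let $\cO$ denote any expression $\Re(e^{-i\Theta/h}(A_1\chi_u+A_2\chi_v))$, with amplitudes like $A$ and $B$. Expanding $h\p_a(A_1e^{-i\Theta/h}\chi_v/\pi)$ gives
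\begin{equation}\label{slave}
\Re(A_1e^{-i\Theta/h}\chi_v)=\sfc\,\Re(A_1e^{-i\Theta/h}\chi_u)+h\p_a\cO+h\cO+O(hF).
\end{equation}
Also $B=\sfc A+ih\p_aB/\pi$. Put $\rho=\Re(\bar u\chi_u)$. The polarised charge identity is $\p_b\rho+\p_a\Re(\bar v\chi_v)=\Re(\bar vF)$. So we obtain
\begin{equation}\label{dens}
\p_b\rho+\p_a(\sfc^2\rho)=\p_aH+\Re(\bar vF),\qquad\cN[\chi]=2\sfc\rho+H',
\end{equation}
where $H$ and $H'$ have the form $h\p_a\cO+h\cO+O(hF)$.

The same formulas hold for $\psi'$, with density $\rho'=\Re(\bar uu')$ and with the error terms in place of $F$. In this case (\ref{slave}), $H$ and $H'$ also contain a smooth multiple of $q'$. The terms involving $q'$ cancel in the charge identity.

Let $\cD=\p_b+\sfc^2\p_a$. By (\ref{flow}), the flow of $\cD$ and its inverse have derivatives $\lesa1$ up to fourth order. So the transport equation in (\ref{dens}) is bounded on $H^{-2}$ and $H^{-3}$. For $\psi'$ it gives
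$$\|\cN[\psi']\|_{L^2_bH^{-2}}\lesa hZ+\|q'\|_{L^2_bH^{-1}},\qquad\|q'\|_{L^2_bH^{-1}}\lesa\kappa\|\cN[\psi']\|_{L^2_bH^{-2}}.$$
As $\kappa$ is small, these norms are $\lesa hZ$ and $\lesa\kappa hZ$ respectively. This proves the bound on $\varkappa(-\infty,b)$.

Now apply (\ref{slave}) once more, to the terms $\cO$ inside $H$ and $H'$. Each of $H,H'$ becomes the sum of a term of size $hZ_0$ in $L^2_bH^{-1}$ and a term of size $h^2Z$ in $L^2_bH^{-2}$. Hence $\rho'$ is the sum of terms of these sizes in $L^2_bH^{-2}$ and $L^2_bH^{-3}$. We also have $\|\rho'\|\lesa Z_0$.

Fix $\xi\le1/h$, and set
$$\Gamma=1+h\xi^2,\qquad\eta^2=\Gamma/\xi,\qquad Z_\xi=h\xi^2\Gamma^{-1}(Z_0+h\xi Z).$$
Commuting $P_\xi$ with $\sfc$ and $\cD$ in (\ref{dens}), we find that $\rho_1=P_\xi\rho$ and $\rho_2=P_\xi'\rho'/Z_\xi$ satisfy
$$\|\rho_l\|\lesa1,\qquad\|\cD\rho_l\|\lesa\Gamma,\qquad\|\rho_l(b_2)\|_{L^2_a}\lesa1,$$
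and, with errors in $L^2$,
$$P_\xi\cN[\chi]=2\sfc\rho_1+O(\eta^2),\qquad P_\xi'\cN[\psi']/Z_\xi=2\sfc\rho_2+O(\eta^2).$$
We claim that
\begin{equation}\label{claim}
\Big|\iint\sfc\rho_1\int_b^{b_2}\sfc\rho_2\Big|\lesa\eta^2.
\end{equation}
Granting this, the corresponding term in (\ref{LP}) is $\lesa\xi^{-1}\eta^2Z_\xi=h(Z_0+h\xi Z)$. Summing over $\xi\le\vartheta/h$ proves the lemma.

\medskip\noindent\textbf{$\bullet$ Proof of (\ref{claim}).}
The case $\xi=1$ is trivial. Otherwise let $\Pi_l=\p_a^{-1}\rho_l$. Then $\|\Pi_l\|_{L^\infty_bL^2_a}+\|\cD\Pi_l\|\lesa\eta^2$. Define
$$\Xi=\frac{\sfc}{\sfc^2+\eta^2},\qquad\mathsf k=\frac{\eta|\p_b\sfc|}{\sfc^2+\eta^2}.$$
Since $\sfc^2\p_a=\cD-\p_b$, we have
\begin{equation}\label{ibp}
\sfc\rho_l=-\p_b(\Xi\Pi_l)+e_l,\qquad|e_l|\le\eta^{-1}\mathsf k|\Pi_l|+\eta^{-1}|\cD\Pi_l|+\eta|\rho_l|.
\end{equation}

We next show that $\int\mathsf k\,db\lesa1$, both on lines $a=\mathrm{const}$ and on integral curves of $\cD$. Up to an error $\lesa1$, the integral is the variation of $\arctan(\sfc/\eta)$ along the curve. Divide the curve into $\Lambda^C$ short pieces. On each piece, Taylor's theorem shows that $\sfc$ is within $\eta$ in $C^1$ of a polynomial of bounded degree. Here we use that $\Lambda$ and $1/\eta$ are bounded by powers of each other or $\eta^{-1}\le\Lambda$. For a polynomial, the variation is bounded in terms of the degree.

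Integrating along the flow gives $\iint\mathsf k|\Pi_l|^2\lesa\eta^4$. Cauchy-Schwarz on the lines $a=\mathrm{const}$ then gives $\|e_l\|_{L^2_aL^1_b}\lesa\eta$. By (\ref{ibp}),
$$\int_b^{b_2}\sfc\rho_2=\Xi\Pi_2+\mathcal E,\qquad\p_b\mathcal E=-e_2,\qquad\|\mathcal E\|_{L^2_aL^\infty_b}\lesa\eta.$$
The term $\Xi\Pi_2$ contributes $\lesa\eta^2$ to (\ref{claim}), because $|\sfc\Xi|\le1$. In $\iint\sfc\rho_1\mathcal E$ we use (\ref{ibp}) again and integrate by parts. The boundary terms and $\iint e_1\mathcal E$ are $\lesa\eta^2$. The remaining term is
$$\Big|\iint\Xi\Pi_1e_2\Big|\le\eta^{-2}\iint|\Pi_1|\big(\mathsf k|\Pi_2|+|\cD\Pi_2|+\eta^2|\rho_2|\big)\lesa\eta^2.$$
This proves (\ref{claim}).
\end{proof}

\subsection{Proof of Proposition \ref{cycle}(c)}
We work in the variables (\ref{scale}), and may assume that $\sfd\ge\Phi^{-N}$. It is enough to bound $\Delta=\sup|\phi-\phi^0|$. The charge identity then bounds the difference of the spinors on null lines, and integrating (\ref{null}) bounds the rest of (\ref{dist}).

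Divide the $b$-interval into at most $C/\delta_3$ strips. One is $|b|\le\tau$. On each strip below it, $E_-$ varies by a factor at most $\e^{-1}$. On each strip above it, the same holds for $b$ and for every $E_i$. This is possible because $z\cI'(z)/\cI(z)$ is increasing.

Let $[b_1,b_2]$ be an upper part of one strip, and let $\Delta$ and $\sfd$ refer to it. We show that if $\Delta\le1$, then
\begin{equation}\label{goal}
\Delta\le\fe:=\Phi^C(\sfd+\Delta^2).
\end{equation}
The constant $C$ in $\fe$ may increase from line to line. By continuity in $b_1$, (\ref{goal}) gives $\Delta\le\Phi^C\sfd$ when $\sfd$ is small. Applying this to the strips in turn proves (c), with $C_*$ independent of $N$.

\medskip\noindent\textbf{$\bullet$ Modulation.}
Suppose first that the strip is not $|b|\le\tau$. Each layer is then empty or contains one packet. In the $l$th layer, let $g^{(l)}$ be the restriction of the \emph{exact} field $\phi$ to the right edge. Apply Lemma \ref{lem-packet} with $\varrho=0$, with this reference field, and with the data of the original packet at $b_*=b_f=b_2$. Call the result $(\psi_l,\phi_l)$. It differs from the original packet by at most $\Phi^C(\Delta+\sfd)$.

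Put $\psi'=\psi-\sum_l\psi_l$, and $\phi_l'=\phi-\phi_l$ in the $l$th layer. Then $\phi_l'$ vanishes on the right edge. The charge identity bounds $\psi'$ on null lines by $\Phi^C(\Delta+\sfd)$, so all quadratic terms are $O(\fe)$. Up to such errors,
\begin{equation}\label{lin}
\p_bu'=i\phi^0v'+i\phi_l'v^0,\qquad\p_av'=i\phi^0u'+i\phi_l'u^0,\qquad\phi_l'=\int_a^{\rm edge}\!\!\int_b^{b_2}\Re(u'\bar v^0+u^0\bar v'),
\end{equation}
and $\psi'$ has zero future data. The purpose of the modulation is that the error in $\phi$ created in other layers does not appear in (\ref{lin}).

Let $\mathcal A_l$ be the smallest $a$-interval containing the $l$th packet throughout the strip, and define
$$X=\sup_b\|u'\|_{L^2_a}+\sup_{a\notin\bigcup\mathcal A_l}\|v'\|_{L^2_b}+\sup_l|\mathcal A_l|^{-\frac12}\|v'\|_{L^2(\mathcal A_l\times[b_1,b_2])}.$$
Each of these norms is estimated by duality. We pair $\psi'$ with a forward solution $\chi$ of the Dirac equation with potential $\phi^0$. It has either unit $L^2$ data on a null line, or a source $|\mathcal A_l|^{-1/2}F$ in its second equation, with $F$ of unit norm and supported over $\mathcal A_l$. By the charge identity, $\chi$ is bounded on all null lines. Absorbing a factor $-i$ into $\chi$, we get
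\begin{equation}\label{dual}
X\le\fe+C\sup_\chi\sum_l\Big|\iint\phi_l'\,\Re(\chi_u\bar v^0+u^0\bar\chi_v)\Big|.
\end{equation}

\medskip\noindent\textbf{$\bullet$ Rescaling a packet.}
For an outgoing packet we first use the symmetry (\ref{scale}) to make the top of the strip equal to $1$. This does not increase $\kappa$ by more than a factor $2$. Let $Y_0$ be a value of $Y$ on the strip, and put $h=P/Y_0$. Use $P^2a/Y_0$ as the new variable $a$, and write $\phi^0=Y_0^{1/2}q$. Divide $u^0$ by $(\kappa P^3/Y_0)^{1/2}$ and $v^0$ by $(\kappa P)^{1/2}$. Rescale $\psi'$ and $\chi$ so that their norms on null lines are preserved. Then (\ref{lin}) becomes the system of Lemma \ref{bil2}, with
$$\phi_l'=\pm(\kappa/h)^{\frac12}\varkappa,\qquad Z\le\Lambda^CX+\fe.$$
The $l$th term of (\ref{dual}) becomes $\kappa h^{-1}|\iint\varkappa\cN[\chi]|$.

We check the hypotheses, with $\Lambda$ replaced by a fixed power of itself. If $|T|\le1$ somewhere, then $h\ge\Lambda^{-1}$. Otherwise (\ref{stat}) gives the required form, with $\pi=1+\e\Sigma'(z)$. Away from the packet we replace $W$ by $\zeta W$ and $\Sigma'$ by $\zeta\Sigma'$. The derivative bounds follow from Lemma \ref{lem-packet}. Since $|\Sigma''|\le C$, in the original variables
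$$|\p_a(\sfc^2)|\le C\frac{\e^2g^2}Y+O\big(\kappa\Lambda^C(1+EY^{-\frac12})\big).$$
As $\e^2g^2/Y=T'/\jT$, this gives (\ref{flow}).

\medskip\noindent\textbf{$\bullet$ Summing the layers.}
By the first part of Lemma \ref{bil2}, the packets other than the outgoing ones contribute at most
$$i_*(\kappa_\lambda+\kappa_\nu)L^{-C}X+\fe\le\Phi^{-\frac15}X+\fe$$
to (\ref{dual}). For the outgoing packets we use the second part, with $\vartheta=\e^{C_1}$ and $\vartheta_1=\e^{C_2n}$, where $1\ll C_1\ll C_2$ are absolute. The sublevel hypothesis holds by (\ref{sub}) for $g_i$, together with $W\prec\kappa_p\e^{-C}E_i$.

The layers are disjoint, so the norms $\|u'\|$ over the outgoing layers have sum at most $Ci_*^{1/2}X$. Since $i_*\kappa_p=K$, these packets contribute at most
$$K\e^{-C}\big(\vartheta+\vartheta^{-1}\vartheta_1^{-2}\kappa_p^{\frac12}\big)X+\fe=o(1)X+\fe.$$
Hence $X\le\fe$, and by (\ref{lin}) also $|\phi_l'|\le\fe$.

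It remains to follow the reference fields from right to left. Let $\Delta_l(b)$ be the supremum of $|\phi-\phi^0|$ on the right edge of the $l$th layer, over $[b,b_2]$. The difference estimate for $S$ in Lemma \ref{lem-packet} gives
\begin{equation}\label{edge}
\Delta_{l-1}(b)\le(1+\kappa_p^{\frac32})\Delta_l(b)+2\kappa_p\int_b^{b_2}\Delta_l+\fe.
\end{equation}
The integral is needed only for outgoing packets. In the norm $\sup_be^{-\sqrt K(b_2-b)}\Delta_l(b)$, each step multiplies by at most $1+3\kappa_p/\sqrt K$. The total loss is $e^{C\sqrt K}\le\Phi^C$. So $\Delta_l\le\fe$ for all $l$, which proves (\ref{goal}).

\medskip\noindent\textbf{$\bullet$ The strip $|b|\le\tau$.}
Here we modulate only the compensators. On the other three layers of each cell, (\ref{packet}) and (\ref{thin}) give
$$\|u^0\|_{L^1_aL^2_b}+\|v^0\|_{L^1_bL^2_a}\le\Omega:=L^{\frac13}.$$
Indeed, an incoming or outgoing packet contributes $O((\kappa\tau)^{1/2}\e^{-C})$, and the mirror layer contributes $O(\Phi^{-\delta_0/2})$.

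Across these three layers $\phi-\phi^0$ therefore changes by at most $C\Omega X+\fe$. Their contribution to (\ref{dual}) is at most $C\Omega\sup|\phi-\phi^0|$, with the supremum taken over them. Across a compensator, Lemma \ref{bil2} bounds $\phi_l'$ on the left edge by $(\kappa_\lambda h)^{1/2}L^{-C}X+\fe\le\Omega X+\fe$. So (\ref{edge}) holds there with this extra term and without the integral.

It follows that $|\phi-\phi^0|\le Ci_*\Omega X+\fe$ outside the compensator layers, and then
$$X\le\big(Ci_*^2\Omega^2+\Phi^{-\frac15}\big)X+\fe.$$
Since $\delta_2\ll\delta_1$, we have $i_*\Omega=o(1)$. Thus $X\le\fe$, and (\ref{goal}) follows. This completes the proof of Proposition \ref{cycle}, and hence of Theorem \ref{main}. \qed

\end{document}
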